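\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{claim}{Claim}
\newenvironment{subproof}{\begin{proof}[Proof of the claim]\renewcommand{\qedsymbol}{$\diamond$}}{\end{proof}}

\newcommand{\dhom}{\delta_{\mathrm{hom}}}
\newcommand{\cF}{\mathcal F}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\east}{east}
\DeclareMathOperator{\north}{north}

\title{Homomorphism Thresholds Are Uncomputable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The homomorphism threshold $\dhom(H)$ is the minimum-degree density above which every $H$-free graph maps to an $H$-free graph of bounded size. The corresponding threshold for bounded chromatic number is known for every $H$, and takes three values for each value of $\chi(H)\ge3$. We prove that homomorphism thresholds admit no such classification. It is undecidable whether $\dhom(H)$ equals the Tur\'an density of $H$, and no algorithm approximates $\dhom(H)$ to a prescribed precision.

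Moreover, for every lower semicomputable real $\alpha\in(0,1]$ we construct a connected graph $H$ and positive integers $p,L$ with
\[
\frac1{1-\dhom(H)}=p-\frac1{L+\alpha}.
\]
Hence the homomorphism threshold of a single graph can be algebraic of any degree, transcendental, or not a computable number at all. The proof expresses $\dhom(H)$, for suitable $H$, as the value of a fractional deletion problem on graphs of bounded degree, and encodes Wang tilings in that problem.
\end{abstract}

\section{Introduction}

Extremal problems for graphs with one forbidden subgraph often have complete solutions. The Erd\H os--Stone theorem \cite{ES46} shows that the largest edge density of large $H$-free graphs is the \emph{Tur\'an density} $1-\frac1{\chi(H)-1}$. A finer question, going back to Erd\H os and Simonovits \cite{ES73}, is how large the minimum degree of an $H$-free graph must be before its structure becomes simple.

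One way to measure simplicity is by coloring. The \emph{chromatic threshold} $\delta_\chi(H)$ is the infimum of those $c$ for which the $H$-free graphs $G$ with $\delta(G)\ge c|G|$ have bounded chromatic number. Here too the answer is complete. Allen, B\"ottcher, Griffiths, Kohayakawa and Morris \cite{ABGKM} proved that if $\chi(H)=r\ge3$, then
\[
\delta_\chi(H)\in\Big\{\frac{r-3}{r-2},\ \frac{2r-5}{2r-3},\ \frac{r-2}{r-1}\Big\},
\]
and they gave a finite criterion for which value occurs.

A coloring does not explain why a graph is $H$-free, and Thomassen \cite{T02} asked for more. The \emph{homomorphism threshold} $\dhom(H)$ is the infimum of those $c\in[0,1]$ for which there is a finite \emph{$H$-free} graph $J$ such that every $H$-free graph $G$ with $\delta(G)\ge c|G|$ has a homomorphism to $J$. It lies between $\delta_\chi(H)$ and the Tur\'an density. \L uczak \cite{L06} proved that $\dhom(K_3)=1/3$, and Goddard and Lyle \cite{GL11} that $\dhom(K_r)=\frac{2r-5}{2r-3}$. For longer odd cycles only bounds are known \cite{ES20,Sankar,WWX}. For graphs of given odd girth, exact thresholds were found by Letzter and Snyder \cite{LS19} and by Ebsen and Schacht \cite{ES20}, and Bourneuf, Steiner, Thomass\'e and Wigderson \cite{BSTW} found them in the asymmetric setting, where source and target avoid different graphs.

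The first exact values for single graphs other than cliques appeared recently. Huang, Rong and Shangguan \cite{HRS} treated cliques glued along a common clique. Gishboliner, Huang and Liu \cite{GHL} proved that $\dhom(K_{1,s,s})=\frac s{2s+1}$ for $s\ge2$, and that $\dhom$ takes infinitely many values on the graphs of each chromatic number $r\ge3$. To our knowledge, all values found so far are rational. See \cite{HL} for a survey.

These results leave the main question open: can $\dhom(H)$ be determined for every $H$, as $\delta_\chi(H)$ was? We show that it cannot. One cannot even recognize the graphs for which the trivial upper bound is tight.

\begin{theorem}\label{thm:undecidable}
There is no algorithm which, given a connected graph $H$, decides whether $\dhom(H)=1-\frac1{\chi(H)-1}$. There is also no algorithm which, given a connected graph $H$ and a rational $\varepsilon>0$, computes $\dhom(H)$ with error at most $\varepsilon$.
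\end{theorem}

This would still allow each individual threshold to be a simple number. Our second result rules that out. A real $\alpha$ is \emph{lower semicomputable} if the set of rationals smaller than $\alpha$ is recursively enumerable.

\begin{theorem}\label{thm:reals}
For every lower semicomputable $\alpha\in(0,1]$ there are positive integers $p,L$ and a connected graph $H$ with $\chi(H)=p+1$ such that
\[
\frac1{1-\dhom(H)}=p-\frac1{L+\alpha}.
\]
\end{theorem}

\begin{corollary}\label{cor}
There is a graph whose homomorphism threshold is not a computable real number, and in particular is transcendental. For every $d\ge1$, there is a graph whose homomorphism threshold is algebraic of degree $d$.
\end{corollary}

Undecidability is known elsewhere in extremal combinatorics, for instance for inequalities between homomorphism densities \cite{HN} and for Tur\'an densities of finite families of hypergraphs \cite{LL}. In our setting the whole computation has to be carried by one forbidden graph. The graphs we construct have large chromatic number, which depends on the computation. We do not know whether Theorem~\ref{thm:undecidable} holds for graphs of bounded chromatic number, and our results say nothing about the value of $\dhom(C_5)$.

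\subsection{Proof sketch}

Suppose that $\chi(H)=p+1$ and that $G$ is $H$-free with minimum degree close to $(1-1/p)|G|$. Then $G$ is close to a complete $p$-partite graph, and the question is which graphs can sit inside its parts. Given a suitable finite family $\cF$ and an integer $k$, we design $H$ so that the graphs excluded from a part are essentially the members of $\cF$, and so that $H$ has \emph{exactly} $kp+1$ vertices.

If every $\cF$-free graph is $k$-colorable, then $G$ maps to $K_{kp}$, which is too small to contain $H$. Suppose instead that a suitable $\cF$-free graph $Q$ needs $k+1$ colors. We put many copies of $Q$ in the first part and many copies of $K_k$ in each other part, and join any two copies in different parts by one random edge. These edges are too sparse to create $H$. In a bounded homomorphic image, however, they become complete joins, and the one additional color needed by $Q$ leaves just enough room for $H$.

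Real numbers enter when the minimum degree is lowered. If the first part shrinks by a factor $1-\beta$, then each vertex of $Q$ can afford to miss a $\beta$-fraction of the second part. Now $Q$ may contain members of $\cF$, provided that none of them has a common neighbor in the second part. In other words, it must be possible to make $Q$ $\cF$-free by deleting a random set that contains each vertex with probability at most $\beta$. Sections~\ref{sec:lower} and~\ref{sec:upper} show that the best such $\beta$ determines $\dhom(H)$.

In Section~\ref{sec:encoding} we choose $\cF$. Its small members are too small to be hit by the random set. They force a graph with no $k$-coloring to contain the space-time diagram of an accepting computation. Its large members lie along the input of the computation, and the cost of hitting them measures the density of ones in that input.

Several ingredients come from earlier work. Joining small cliques by single random edges to force a clique in every bounded image, and using $K_{|H|-1}$ as the target in the upper bound, are ideas of Gishboliner, Huang and Liu \cite{GHL}. Attaching a small graph to large independent sets to raise its minimum degree goes back to Hajnal (see \cite{ES73}) and is also the basis of \cite{BSTW}. Random deletion sets are used in Dvo\v r\'ak's notion of fractional fragility \cite{D16}, and Wang tilings were encoded by local conditions on bounded-degree graphs by Cs\'oka \cite{Cs}. The list and equality gadgets below are of the kind familiar from NP-hardness proofs for coloring.

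\section{Non-existence of homomorphisms}\label{sec:lower}

Graphs are finite and simple, $|G|$ is the number of vertices of $G$, and copies need not be induced. Colorings need not be proper unless we say so, but ``$k$-colorable'' has its usual meaning. We write $K_p(s)$ for the complete $p$-partite graph with classes of size $s$.

\subsection{Random transversals}

Let $\cF$ be a finite family of graphs. A \emph{transversal} in a graph $Q$ is a set of vertices meeting every copy of every member of $\cF$. Let $\beta_\cF(Q)$ be the least $\beta$ for which there is a random transversal $S$ with $\PP(v\in S)\le\beta$ for all $v\in V(Q)$. This is the value of a linear program, so it is attained by a distribution with rational probabilities. It does not increase when we pass to a subgraph. It is $0$ if $Q$ is $\cF$-free, and at least $1/|F|$ if $Q$ contains $F\in\cF$. Put
\[
\beta(\cF,k)=\inf\{\beta_\cF(Q):\chi(Q)>k\}.
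\]

Let $T_\Delta$ be the tree obtained from the star $K_{1,\Delta+1}$ by attaching a path with four edges at its center. It has a matching of size three, and one class of its bipartition has three vertices. We call $(\cF,k,\Delta)$ \emph{suitable} if $\Delta\ge k\ge200$, $T_\Delta\in\cF$, and every member of $\cF$ is connected, has a matching of size three, and is not a subgraph of $K_k$.

In Sections~\ref{sec:lower} and~\ref{sec:upper} we fix a suitable triple, write $\cF=\{F_1,\dots,F_m\}$, and let $f=\max_i|F_i|$.

\subsection{The forbidden graph}\label{sec:H}

We first build a graph which, when colored with a prescribed number of colors, has to choose one member of $\cF$ and make it monochromatic. Take the palette $P=\{0,a_1,\dots,a_m,c_1,\dots,c_f\}$, of size $p_0=m+f+1$. Let $\Gamma$ be the graph consisting of
\begin{itemize}
\item a clique $\{r_x:x\in P\}$;
\item a vertex $w$, adjacent to $r_x$ for all $x\notin\{a_1,\dots,a_m\}$;
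\item for $i\in[m]$ and $j\in[f]$, a vertex $y_{ij}$, adjacent to $w$ and to $r_x$ for all $x\notin\{a_i,c_j\}$.
\end{itemize}
Replace each vertex of $\Gamma$ by an independent set of $p_0\Delta+3$ vertices, called its \emph{blob}, and each edge by a complete bipartite graph. Add disjoint copies of $F_1,\dots,F_m$, and make $F_i$ complete to the blobs of $r_{a_1},\dots,r_{a_m}$ and of $y_{i1},\dots,y_{if}$. Call the result $H_0$.

\begin{lemma}\label{lem:gadget}
The graph $H_0$ has the following properties.
\begin{enumerate}
\item[(i)] For each $i$, it has a coloring with $p_0$ colors whose monochromatic edges are exactly the edges of $F_i$.
\item[(ii)] Let $|U|\le2$, and color $H_0-U$ with at most $p_0$ colors so that every vertex has at most $\Delta$ neighbors of its own color. Then for some $i$ the graph $F_i-U$ is monochromatic, and each of $p_0-1$ other colors appears on a vertex complete to $F_i$.
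\end{enumerate}
\end{lemma}

\begin{proof}
For (i), give the blob of $r_x$ color $x$, the blob of $w$ color $a_i$, and the blob of $y_{ij}$ color $c_j$. For $i'\ne i$, give the blob of $y_{i'j}$ color $a_{i'}$, and color $F_{i'}$ injectively from $\{c_1,\dots,c_f\}$. Give all of $F_i$ color $0$.

For (ii), choose in each blob a \emph{main color} which appears on more than $\Delta$ of its vertices. No vertex complete to the blob has this color. Hence the main colors form a proper coloring of $\Gamma$, and we may name the colors so that $r_x$ has color $x$. Then $w$ has color $a_i$ for some $i$, and so $y_{ij}$ has color $c_j$ for every $j$. Thus every nonzero color is the main color of a blob complete to $F_i$, and all of $F_i-U$ has color $0$.
\end{proof}

Put $q=|H_0|-kp_0-1$, which is positive, and $p=p_0+q$. Let $H$ be the join of $H_0$ and $q$ independent sets $B_1,\dots,B_q$, each of size $k-1$. We call $H_0,B_1,\dots,B_q$ the \emph{factors} of $H$. Note that $H$ is connected, that it is computable from $(\cF,k,\Delta)$, and that
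\[
|H|=|H_0|+(k-1)q=kp+1.
\]

\begin{lemma}\label{lem:H}
We have $\chi(H)=p+1$, and $H$ is a subgraph of each of the following graphs:
\begin{enumerate}
\item[(i)] a member of $\cF$ together with a disjoint copy of $K_p(|H|)$, of which $p-1$ classes are complete to it;
\item[(ii)] the join of $K_p(|H|)$ and three isolated vertices;
\item[(iii)] the join of $K_{k(p-1)}$ and $k+1$ isolated vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend a coloring from Lemma~\ref{lem:gadget}(i) by giving each $B_s$ a new color. This proves (i). When $F_i=T_\Delta$, an independent set of three vertices meets all monochromatic edges, which proves (ii) and $\chi(H)\le p+1$. Lemma~\ref{lem:gadget}(ii) gives $\chi(H_0)>p_0$, so $\chi(H)=p+1$. Finally, (iii) holds because $|H|=kp+1$ and a blob contains an independent set of size $k+1$.
\end{proof}

\subsection{A general construction}

\begin{proposition}\label{prop:lower}
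Let $Q$ be a $K_{3,k-1}$-free graph with maximum degree at most $\Delta$ and $\chi(Q)>k$. Then
\[
\dhom(H)\ge1-\frac1{p-\beta_\cF(Q)}.
\]
\end{proposition}

\begin{proof}
Put $\beta=\beta_\cF(Q)$ and fix an integer $N$. We construct $H$-free graphs $G$, with $\delta(G)/|G|$ tending to the stated bound, that have no homomorphism to an $H$-free graph on at most $N$ vertices.

Let $Q_1=Q$ and $Q_2=\dots=Q_p=K_k$. For $i\in[p]$, let $X_i$ be the disjoint union of $n_0$ copies of $Q_i$, called \emph{pieces}. Given a piece of $X_i$ and a piece of $X_j$ with $i<j$, choose $(a,b)\in V(Q_i)\times V(Q_j)$ uniformly at random, and join the copy of $a$ in the first to the copy of $b$ in the second. Say that this edge has \emph{position} $(a,b)$. Make all choices independently, and put $\eta=N^{-|Q|}$. For large $n_0$ we have
\[
p^2|Q|^2\,4^{n_0}\big(1-|Q|^{-2}\big)^{\eta^2n_0^2}<1.
\]
By the union bound, we can therefore fix the choices so that, for all $i<j$, every position occurs between any $\eta n_0$ pieces of $X_i$ and any $\eta n_0$ pieces of $X_j$.

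Let $\nu$ be large and sufficiently divisible. Add independent sets $W_1,\dots,W_p$ with $|W_1|=(1-\beta)\nu$ and $|W_j|=\nu$ for $j\ge2$. Make $W_j$ complete to $X_i\cup W_i$ for all $i\ne j$, with one exception. Assign a transversal $S_y$ of $Q$ to each $y\in W_2$, so that every vertex of $Q$ lies in at most $\beta\nu$ of them, and delete the edges from $y$ to the copy of $S_y$ in every piece of $X_1$. Call the resulting graph $G$. As $\nu\to\infty$, it has $(p-\beta)\nu+O(1)$ vertices, and each vertex has at most $\nu+O(1)$ non-neighbors. So its minimum degree is as required.

\begin{claim}
Every graph $J$ on at most $N$ vertices to which $G$ has a homomorphism contains $H$.
\end{claim}

\begin{subproof}
In each $X_i$, at least $\eta n_0$ pieces are mapped to $J$ by the same homomorphism $\varphi_i:Q_i\to J$. Every position occurs between these pieces, so the images of $\varphi_1,\dots,\varphi_p$ are pairwise complete to each other, and in particular disjoint. The first has at least $k+1$ vertices, and the others are cliques of size $k$. Now apply Lemma~\ref{lem:H}(iii).
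\end{subproof}

\begin{claim}
The graph $G$ is $H$-free.
\end{claim}

\begin{subproof}
Suppose that $G$ contains $H$, and give a vertex of $H$ color $i$ if it lies in $X_i\cup W_i$. Every monochromatic edge lies inside a piece, so each vertex has at most $\Delta$ neighbors of its own color. We will repeatedly use that two pieces are joined by at most one edge.

Call a color \emph{shared} if it appears in two different factors of $H$. The vertices of a shared color induce a connected subgraph with an edge, so they lie in one piece. At most one color is shared. Indeed, let $u,u'$ have the same color and lie in different factors, and let $v,v'$ be such a pair for another color. Then each of $u,u'$ is adjacent to one of $v,v'$, which gives two edges between two pieces.

Suppose first that some $B_s$ is colored entirely with the shared color. Pieces are $K_{3,k-1}$-free, so the set $U$ of other vertices of this color has size at most two. Each of the other $q-1$ sets $B_{s'}$ therefore contains a color that is not shared, and $H_0-U$ receives at most $p-q=p_0$ colors. By Lemma~\ref{lem:gadget}(ii), some $F_i-U$ is monochromatic. It contains an edge, since $F_i$ has a matching of size three. This edge lies in a piece other than the one containing $B_s$, and it is complete to $B_s$, a contradiction.

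Hence every $B_s$ contains a color that is not shared, and $H_0$ receives at most $p_0$ colors. By Lemma~\ref{lem:gadget}(ii), some $F_i$ is monochromatic. Counting also the colors in the sets $B_s$, each of the other $p-1$ colors appears on a vertex complete to $F_i$. As $F_i$ is connected and is not a subgraph of $K_k$, it lies in a piece of $X_1$. Let $y$ be a vertex of color $2$ complete to $F_i$. Then $y\notin X_2$, as otherwise two pieces would be joined by several edges. Also $y\notin W_2$, since $S_y$ is a transversal. This is a contradiction.
\end{subproof}

The two claims prove the proposition.
\end{proof}

\section{Existence of homomorphisms}\label{sec:upper}

We use three known results.

\begin{theorem}[Alon and Sudakov \cite{AS06}]\label{thm:AS}
Let $\chi(H)=p+1\ge3$ and $\varepsilon>0$. Every $n$-vertex $H$-free graph with minimum degree at least $\big(1-\frac1{p-1/3}+\varepsilon\big)n$ can be made $p$-colorable by deleting $o(n^2)$ edges.
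\end{theorem}

\begin{theorem}[Erd\H os \cite{E64}]\label{thm:Erdos}
For fixed $p$ and $s$, an $n$-vertex $p$-uniform hypergraph that contains no complete $p$-partite hypergraph with classes of size $s$ has $o(n^p)$ edges.
\end{theorem}

The third is the Lov\'asz Local Lemma \cite[Lemma 5.1.1]{AlonSpencer}, with weights $2\PP(E)$.

\begin{lemma}\label{lem:LLL}
Consider finitely many events with a dependency graph. Suppose that, for each event, the probabilities of the event and of its neighbors sum to at most $1/4$. Then with probability at least $\prod_E(1-2\PP(E))$ none of the events occurs.
\end{lemma}

Let $H$ and $p$ be as in Section~\ref{sec:H}, and put
\[
\theta_0=\min\Big\{\frac3{2f},\ \frac1{10^7\Delta}\Big\}.
\]

\begin{proposition}\label{prop:upper}
We have
\[
\dhom(H)\le1-\frac1{p-\min\{\beta(\cF,k),\theta_0\}}.
\]
\end{proposition}

The proof reverses the construction of Proposition~\ref{prop:lower}. We split a dense $H$-free graph into $p$ parts. If it is not $kp$-colorable, then some part contains a critical graph $Q$ with $\chi(Q)>k$. The tree $T_\Delta$ forces the vertices of $Q$ to have few neighbors in their own part, so they miss few vertices elsewhere. The non-neighbors in $Q$ of random vertices from the other parts then form a random transversal that is too cheap to exist.

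\begin{proof}
Since $H$ is connected, we may ignore finitely many $H$-free graphs, by adding them to the target as separate components. The Erd\H os--Stone theorem thus gives $\dhom(H)\le1-1/p$, which settles the case $\beta(\cF,k)=0$. Otherwise fix $0<\theta<\min\{\beta(\cF,k),\theta_0\}$, and note that $\theta<10^{-9}$. As $K_{kp}$ is $H$-free, it suffices to show that every large $n$-vertex $H$-free graph $G$ with $\delta(G)\ge\big(1-\frac1{p-\theta}\big)n$ is $kp$-colorable. Suppose that there are arbitrarily large counterexamples $G$. All asymptotic notation refers to $n\to\infty$ and is uniform over vertices and subgraphs.

Put $\nu=n/(p-\theta)$, so that each vertex has at most $\nu$ non-neighbors, including itself. Apply Theorem~\ref{thm:AS}, and discard the $o(n)$ vertices with many neighbors in their own class. We obtain disjoint sets $W_1,\dots,W_p$, covering all but $o(n)$ vertices, such that each vertex of $W_i$ has $o(n)$ neighbors in $W_i$. Write $w_i=|W_i|/\nu$. Then $w_i\le1+o(1)$ and $\sum_i(1-w_i)=\theta+o(1)$, so
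\begin{equation}\label{eq:sizes}
1-w_i\le\theta+o(1)\quad\text{and}\quad(1-w_i)+(1-w_j)\le\theta+o(1)\qquad\text{for }i\ne j.
\end{equation}
For $v\in V(G)$, let $m_j(v)=|W_j\setminus N(v)|/\nu$. Then $\sum_jm_j(v)\le1$. In particular, if $v$ has $o(n)$ neighbors in $W_i$, then
\begin{equation}\label{eq:miss}
\sum_{j\ne i}m_j(v)\le1-w_i+o(1)\le\theta+o(1).
\end{equation}
Call a set \emph{large} if it has at least $10\theta\nu$ vertices.

\begin{claim}\label{cl:embed}
Fix $\gamma>0$. Let $A_j\subseteq W_j$ for $j\in[p]$ be sets of size at least $\gamma\nu$, all but at most one of which are large. If $n$ is large enough, then $G$ contains a copy of $K_p(|H|)$ with one class in each $A_j$.
\end{claim}

\begin{subproof}
Say that $A_2,\dots,A_p$ are large, and fix $y_1\in A_1$. By \eqref{eq:miss}, the sets $A_j'=A_j\cap N(y_1)$ with $j\ge2$ have at least $8.5\,\theta\nu$ vertices. Choose $y_j\in A_j'$ uniformly and independently. For distinct $i,j\ge2$, let $E_{ij}$ be the event that $y_i$ and $y_j$ are non-adjacent. Again by \eqref{eq:miss}, for each $i$ we have
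\[
\sum_j\PP(E_{ij})\le\frac{\theta+o(1)}{8.5\,\theta}\le\frac18.
\]
The event $E_{ij}$ is independent of the family of events involving neither $i$ nor $j$. By Lemma~\ref{lem:LLL}, the vertices $y_1,\dots,y_p$ form a clique with probability at least $2^{-p^2}$. Summing over $y_1$ gives $\Omega(n^p)$ cliques with one vertex in each $A_j$. Apply Theorem~\ref{thm:Erdos} to the hypergraph of these cliques.
\end{subproof}

\begin{claim}\label{cl:common}
Let $i\in[p]$, let $F$ be a copy in $G$ of a member of $\cF$, and for $j\ne i$ let $A_j$ be the common neighborhood of $V(F)$ in $W_j$. If all but at most one of these sets are large, then one of them has size $o(n)$.
\end{claim}

\begin{subproof}
Otherwise Claim~\ref{cl:embed}, with $A_i=W_i\setminus V(F)$, and Lemma~\ref{lem:H}(i) give a copy of $H$.
\end{subproof}

Partition $V(G)$ into $V_1,\dots,V_p$ by putting each vertex $v$ in a set $V_i$ for which $m_i(v)$ is largest. If $v\in V_i$, then $m_j(v)\le1/2$ for all $j\ne i$. Call $v\in V_i$ \emph{bad} if $\sum_{j\ne i}m_j(v)>1/20$.

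\begin{claim}\label{cl:bad}
There are fewer than $180$ bad vertices.
\end{claim}

\begin{subproof}
Choose $y_j\in W_j$ uniformly and independently for $j\in[p]$. For a bad vertex $v$, the numbers $x_j=m_j(v)/w_j$ are at most $0.96$ and have sum at most $1.01$. Since $1-x\ge e^{-4x}$ on $[0,0.96]$, the vertex $v$ is adjacent to all the $y_j$ with probability $\prod_j(1-x_j)\ge e^{-4.04}>1/60$.

Suppose that there are $180$ bad vertices, and let $Z$ count those among them that are adjacent to all the $y_j$. Then $\mathbb E\binom Z3\ge\mathbb EZ-2\ge1$. So some three bad vertices are all adjacent to all the $y_j$ with probability at least $\binom{180}3^{-1}>10^{-6}$. Their common neighborhood in each $W_j$ is therefore large. Claim~\ref{cl:embed} and Lemma~\ref{lem:H}(ii) now give a copy of $H$.
\end{subproof}

As $\chi(G)>kp$, there is an index $i$ such that $G[V_i]$ has a subgraph $Q$ with $\chi(Q)>k$ and $\delta(Q)\ge k$. Fix $i$ and $Q$.

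\begin{claim}\label{cl:degree}
Every vertex of $Q$ has at most $\Delta+4$ neighbors in $W_i$, and at most $\Delta+4$ neighbors in $Q$.
\end{claim}

\begin{subproof}
Let $v\in V(Q)$. By Claim~\ref{cl:bad} and $k\ge200$, there is a path $vx_1x_2x_3x_4$ in $Q$ in which no $x_s$ is bad. If $v$ has $\Delta+5$ neighbors in $W_i$, then $\Delta+1$ of them form, with this path, a copy of $T_\Delta$. For each $j\ne i$, at most
\[
\Big(\frac12+\frac4{20}+(\Delta+1)(\theta+o(1))\Big)\nu\le0.8\,\nu
\]
vertices of $W_j$ fail to be complete to this copy. This contradicts Claim~\ref{cl:common}, and proves the first statement. It follows that \eqref{eq:miss} holds for every vertex of $Q$. The same argument, with the $\Delta+1$ leaves taken in $Q$, now proves the second statement.
\end{subproof}

Let $F$ be a copy in $Q$ of a member of $\cF$. By \eqref{eq:miss}, at most $f(\theta+o(1))\nu\le(3/2+o(1))\nu$ vertices of $\bigcup_{j\ne i}W_j$ fail to be complete to $F$. So the common neighborhood of $F$ in $W_j$ is large for all but at most one $j\ne i$. By Claim~\ref{cl:common}, one of these common neighborhoods has size $o(n)$.

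Choose $y_j\in W_j$ uniformly and independently for $j\ne i$, and let $S_0$ be the set of vertices of $Q$ that are non-adjacent to some $y_j$. We have just shown that each copy $F$ avoids $S_0$ with probability $o(1)$. Add to $S_0$ the vertices of all copies that avoid it, obtaining a transversal $S$. The members of $\cF$ are connected and $Q$ has bounded degree, so each vertex lies in $O(1)$ copies. By \eqref{eq:miss} and \eqref{eq:sizes}, with $d=1-w_i$, every $v\in V(Q)$ satisfies
\[
\PP(v\in S)\le\sum_{j\ne i}\frac{m_j(v)}{w_j}+o(1)\le\frac d{1-\theta+d}+o(1)\le\theta+o(1),
\]
where the last step uses $d\le\theta+o(1)$. Thus $\beta_\cF(Q)<\beta(\cF,k)$ for large $n$, although $\chi(Q)>k$. This is a contradiction.
\end{proof}

\section{Encoding computations}\label{sec:encoding}

It remains to construct suitable triples for which $\beta(\cF,k)$ encodes a computation.

\subsection{Wang tiles}

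A \emph{tile} is a unit square with colored west, south, east and north sides. One of the colors is \emph{white}. A \emph{tiling} places a tile from a given finite set on each square of a finite rectangle, so that touching sides have the same color and a side is white exactly when it is on the boundary. The next lemma is the standard simulation of Turing machines by tilings; see for example \cite{vEB}.

\begin{lemma}\label{lem:tiles}
Given $\ell\ge1$ and a Turing machine recognizing a set $\Lambda$ of nonempty binary words, one can compute a finite set of tiles, each with a label in $\{0,1,*\}$, with the following property. The labels along the bottom row of every tiling read
\begin{equation}\label{eq:row}
*\ b_1*^\ell\ b_2*^\ell\ \cdots\ b_r*^\ell\ *^j
\end{equation}
for some $b_1\cdots b_r\in\Lambda$ and $j\ge0$, and every word of $\Lambda$ arises from some tiling.
\end{lemma}

\begin{proof}
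Take a deterministic one-tape machine that works within the space occupied by its input. It checks that the input has the form \eqref{eq:row}, and simulates the given machine on $b_1\cdots b_r$. If the simulation accepts without running out of space, it returns to the leftmost position and accepts. Include the state in the symbol under the head, so that each symbol is determined by three symbols at the previous time.

A tile records three consecutive symbols, using a border symbol beyond the ends of the tape, and two flags saying whether the time is the first and whether it is the last. Its west and east sides carry the left and right pairs of symbols, together with the flags. Its south side carries the middle symbol, and its north side the successor of that symbol. The sides that the tile declares to be on the boundary are white instead. In the first row allow only tiles consistent with an initial configuration, and in the top left corner only tiles showing acceptance. Then the tilings are the space-time diagrams of accepting runs. Label the tiles of the first row by their input symbols, and all other tiles by $*$.
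\end{proof}

Two tiles $\sigma,\tau$ form a \emph{horizontal pair} if the east side of $\sigma$ and the west side of $\tau$ have the same non-white color, their north sides are both white or both non-white, and the same holds for their south sides. \emph{Vertical pairs} are defined symmetrically, with $\tau$ above $\sigma$. Neighboring tiles in a tiling form such pairs.

\subsection{Circuits}

Fix a set of tiles from Lemma~\ref{lem:tiles}, number them $1,\dots,M$, and put $k=3M+200$ and $\Delta=3k$. We consider graphs whose vertices are partitioned into an independent set of \emph{ports} and cliques called \emph{cores}, with no edges between different cores. A port is \emph{attached} to a core if it has a neighbor in it. Each core is of one of two kinds.
\begin{itemize}
\item A \emph{wire} has $k-1$ vertices and is complete to two ports.
\item A \emph{cell} has a tile $\tau\in[M]$ as its \emph{type}. If the west and south sides of $\tau$ are white, then the cell is a \emph{root} and has $k$ vertices. Otherwise it has $k-1$ vertices and is complete to one port, its \emph{output}. In both cases the cell is partitioned into \emph{groups}: an east group of size $2$, a north group of size $\tau+3$, an extra group of size $3$ if $\tau$ has label $1$, and a main group consisting of the remaining vertices. Each group is complete to a port, called the corresponding \emph{input}. The inputs and the output of a cell are all distinct.
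\end{itemize}
There are no other edges. The size of a main group lies between $M+4$ and $k-6$. So the kind and type of a core, and the roles of its ports, can be read off from the numbers of neighbors that the ports have in it.

The east input of a cell is \emph{active} if the east side of its type is not white, and likewise for the north input. All other inputs are \emph{passive}. We write $D=\east(C)$ if the output of the cell $D$ is the east input of the cell $C$, and define $\north(C)$ similarly. A graph of this form is a \emph{circuit} if it obeys three rules.
\begin{enumerate}
\item[(R1)] A port that is attached to a wire or is a passive input is attached to at most two wires and at most one cell, and is neither an output nor an active input. Any other port is the output of at most one cell, the east input of at most one cell, and the north input of at most one cell.
\item[(R2)] The types of $C$ and $\east(C)$ form a horizontal pair, and the types of $C$ and $\north(C)$ form a vertical pair, whenever these cells exist.
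\item[(R3)] We have $\east(\north(C))=\north(\east(C))$ whenever both cells exist.
\end{enumerate}
Deleting cores from a circuit leaves a circuit.

\begin{lemma}\label{lem:basic}
In a circuit, every core vertex has degree $k$. Every port has degree at most $\Delta$ and different from $k$, and a port of degree at least $k$ is complete to some core. Circuits are $K_{3,k-1}$-free, and a circuit without a root is $k$-colorable.
\end{lemma}

\begin{proof}
The degrees of core vertices are immediate. By (R1), a port has degree $a(k-1)+\mu$, where $a\le2$ is the number of cores to which it is complete, and $\mu=0$ or $2\le\mu\le k-6$. This gives the statements about ports. If there is no root, give the ports one color and use the other $k-1$ colors on each core.

Suppose that $A$ is complete to $B$, with $|A|=3$ and $|B|=k-1$. No vertex has three neighbors that are ports, so $A$ contains a vertex $u$ of some core $C$. Then $B\subseteq N(u)$ meets $C$, so $A$ consists of ports and vertices of $C$. If $A\subseteq C$, then $|B|\le|N(u)\setminus A|=k-2$, which is false. Otherwise $A$ contains a port, so $B\subseteq C\setminus A$. Then $C$ is a root and $A$ contains two ports. But a vertex of a root is adjacent to only one port.
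\end{proof}

Each core is attached to at most five ports, and each port to at most three cores. So there is an \emph{absolute} integer constant $\kappa\ge10$ such that every ball of radius $10$ in a circuit has fewer than $\kappa k$ vertices. Put $h=\kappa k+5$. Let $\cF_0$ be the family of connected graphs with at most $h$ vertices that have a matching of size three and are not subgraphs of any circuit.

The family $\cF_0$ is computable from the tiles, since a graph on at most $h$ vertices that lies in a circuit lies in one with at most $h$ cores. It contains $T_\Delta$, by the degree bound in Lemma~\ref{lem:basic}. As $K_k$ is a subgraph of a circuit, $(\cF_0,k,\Delta)$ is suitable.

\begin{lemma}\label{lem:local}
Every $\cF_0$-free graph $Q$ with $\delta(Q)\ge k$ is a circuit.
\end{lemma}

\begin{proof}
Take a connected subgraph of $Q$ with at most $\kappa k$ vertices, and add a path with five edges starting at one of its vertices. The result is connected, has at most $h$ vertices, and has a matching of size three, so it is a subgraph of a circuit. In particular, a ball of radius $10$ in $Q$ has fewer than $\kappa k$ vertices, since otherwise the first $\kappa k$ vertices of a breadth-first search tree would contradict the choice of $\kappa$.

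Fix $v\in V(Q)$. We may now regard the subgraph induced by the ball of radius $10$ around $v$ as a subgraph of a circuit $Z$. Let $C$ be a core of $Z$ containing a vertex $u$ at distance at most $8$ from $v$ in $Q$. Since $d_Q(u)\ge k=d_Z(u)$, the graphs $Q$ and $Z$ have the same edges at $u$. Hence all of $C$ is within distance $9$ of $v$, and for the same reason $Q$ and $Z$ have the same edges at every vertex of $C$. Delete all cores from $Z$ other than these cores $C$. Then $Q$ and the remaining circuit have the same edges at every vertex within distance $7$ of $v$. By Lemma~\ref{lem:basic}, such a vertex is a core vertex exactly when it has degree $k$ in $Q$.

Define the cores of $Q$ to be the components of the subgraph induced by the vertices of degree $k$, and let the other vertices be ports. This agrees with the local description around every $v$. So do the kinds, types and roles, since they are determined by numbers of neighbors. Each requirement in the definition of a circuit concerns only the vertices within distance $6$ of some vertex. Therefore they all hold in $Q$.
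\end{proof}

A \emph{diagram} in a circuit is an array of cells $C_{x,y}$, with $0\le x\le a$ and $0\le y\le b$, whose types form a tiling, such that $C_{x+1,y}=\east(C_{x,y})$ for $x<a$, $C_{x,y+1}=\north(C_{x,y})$ for $y<b$, and the cells $C_{x,0}$ are distinct.

\begin{lemma}\label{lem:sound}
Every $\cF_0$-free graph with chromatic number greater than $k$ has a subgraph which is a circuit containing a diagram.
\end{lemma}

\begin{proof}
Pass to a subgraph $Q$ with $\chi(Q)>k$ and $\delta(Q)\ge k$. By Lemmas~\ref{lem:local} and~\ref{lem:basic}, it is a circuit and has a root $C_{0,0}$. Every port of $Q$ is complete to some core, so by (R1) every active input is an output. Passive inputs are not outputs. Hence $\east(C)$ exists exactly when the east side of the type of $C$ is not white, and likewise for $\north(C)$.

By (R1), the partial maps $\east$ and $\north$ are injective. The root has no output, so it is in the image of neither. The cells $C_{x,0}=\east^x(C_{0,0})$ are therefore distinct. As $Q$ is finite, this sequence ends at some $C_{a,0}$, whose east side is white. Similarly, the sequence $C_{0,y}=\north^y(C_{0,0})$ ends at some $C_{0,b}$.

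We fill in the array by induction on $x+y$. By (R2), whether the north side is white is constant along each row, and whether the east side is white is constant along each column. So, for $x<a$ and $y<b$, both $\north(C_{x+1,y})$ and $\east(C_{x,y+1})$ exist. They are equal by (R3), and we call this cell $C_{x+1,y+1}$. By (R2), touching sides match and exactly the boundary sides are white.
\end{proof}

Conversely, given a tiling $\mathcal R$, we construct a circuit $Q(\mathcal R)$. Take one cell for each square, of the type placed there. Let each active input be the output of the neighboring cell to the east or north. Let the passive inputs be distinct new ports, arrange them in any order, and join consecutive ones by a wire. Rules (R1)--(R3) hold, and the cells form a diagram whose bottom left cell is the only root.

\begin{lemma}\label{lem:complete}
For every tiling $\mathcal R$, we have $\chi(Q(\mathcal R))>k$.
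\end{lemma}

\begin{proof}
In a proper $k$-coloring, the two ports of a wire have the same color. So all passive inputs have the same color, say $1$. If all inputs of a cell other than the root have color $1$, then the cell uses the other $k-1$ colors, and its output has color $1$. By induction from the top right corner, all ports have color $1$. The root is then a $k$-clique on which color $1$ does not appear, which is impossible.
\end{proof}

\subsection{Encoding a real number}

Let $\alpha\in(0,1]$ be lower semicomputable. Then the set
\[
\Lambda=\Big\{b_1\cdots b_r:\ r\ge1,\ \frac{2+b_1+\dots+b_r}r<\alpha\Big\}
\]
of binary words is recursively enumerable. Apply Lemma~\ref{lem:tiles} to $\Lambda$ with the absolute constant $\ell=10^8\kappa$. Define $k$, $\Delta$ and $\cF_0$ from the resulting tiles as above, and put $L=\ell(k+2)+k$.

Consider any sequence $\tau_1,\dots,\tau_\ell$ of tiles with white south sides and non-white west sides, in which $\tau_1$ has a label $b\in\{0,1\}$ and the others have label $*$. Its \emph{pattern} is the following graph. Take cells $C_1,\dots,C_\ell$ of these types, with all their ports, and let $z_i$ be the output of $C_i$. The east input of $C_i$ is $z_{i+1}$ for $i<\ell$, and all other ports are distinct. Let $z_{\ell+1}$ be the east input of $C_\ell$, and add a clique $C_{\ell+1}$ of size $k-1$ complete to it. Finally, add a pendant vertex adjacent to $z_1$. The pattern has $L+b+1$ vertices.

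Let $\cF$ consist of $\cF_0$ and all patterns. Then $(\cF,k,\Delta)$ is suitable. As $h<L$, its members have at most $L+2$ vertices, and so
\begin{equation}\label{eq:theta}
\theta_0>1/L.
\end{equation}

Consider a diagram in a circuit, with bottom row \eqref{eq:row}. For $s\in[r]$, the $s$-th \emph{block} consists of the $\ell+1$ cells corresponding to $b_s*^\ell$. Let $D_s$ be the union of these cells and of all ports attached to the first $\ell$ of them. Let $U_s\subseteq D_s$ be the east group of the last cell of the block, and let $U_0$ be the east group of the root $C_{0,0}$.

The outputs, north inputs, main inputs and extra inputs of the cells in the bottom row are all distinct. This follows from (R1), since an active north input is the output of a cell whose south side is not white. Consequently, $U_0,D_1,\dots,D_r$ are pairwise disjoint, $|D_s|=L+b_s$, and each of the sets
\begin{equation}\label{eq:copies}
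D_s\cup\{u\},\qquad s\in[r],\quad u\in U_{s-1},
\end{equation}
is the vertex set of a copy of a pattern.

\begin{lemma}\label{lem:rigid}
In $Q(\mathcal R)$, the vertex set of every copy of a member of $\cF$ is one of the sets \eqref{eq:copies}.
\end{lemma}

\begin{proof}
A circuit is $\cF_0$-free, so consider a copy of a pattern, and identify the pattern with this copy. A clique in a circuit meets at most one core and contains at most one port. Hence a $k$-clique is either a root, or a core of size $k-1$ together with a port complete to it. In both cases, a vertex outside the clique with two neighbors in it is a port.

Apply this to $K=C_i\cup\{z_i\}$, where $i\le\ell$. The inputs of $C_i$ in the pattern are ports of $Q(\mathcal R)$, so $C_i$ consists of core vertices. Suppose that $K$ is a root. Then $z_i$ has just one neighbor outside $K$. This neighbor is also adjacent to a vertex of $C_i$, so it is one of the inputs of $C_i$ in the pattern. However, $z_i$ has a different neighbor outside $K$: the pendant vertex if $i=1$, and a vertex of $C_{i-1}$ otherwise. This contradiction shows that $C_i$ is a core and $z_i$ is a port complete to it.

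Each vertex of $C_i$ is adjacent to exactly one port besides $z_i$. So $C_i$ is a cell with output $z_i$, and it has the same groups as in the pattern. In particular, it has type $\tau_i$. It follows that $C_1,\dots,C_\ell$ are consecutive cells of the bottom row, and hence the first $\ell$ cells of some block, say the $s$-th. The port $z_{\ell+1}$ is the output of the last cell of this block. It lies in only one $k$-clique, so $C_{\ell+1}$ is that cell. Finally, the neighbors of $z_1$ outside $C_1$ form the set $U_{s-1}$, which therefore contains the pendant vertex.
\end{proof}

\begin{proposition}\label{prop:value}
We have
\[
\beta(\cF,k)=\inf_{\mathcal R}\beta_\cF(Q(\mathcal R))=\frac1{L+\alpha},
\]
where the infimum is over all tilings.
\end{proposition}

\begin{proof}
Let $\chi(Q)>k$. We first show that $\beta_\cF(Q)\ge1/(L+\alpha)$. If $Q$ contains a member of $\cF_0$, then $\beta_\cF(Q)\ge1/h>1/L$. Otherwise, by Lemma~\ref{lem:sound}, we may assume that $Q$ is a circuit with a diagram. Let $b_1\cdots b_r\in\Lambda$ be its word, and let $S$ be a transversal. Put $x_s=1$ if $U_s\subseteq S$, and $x_s=0$ otherwise. If $x_{s-1}=0$, then $S$ meets $D_s$, by \eqref{eq:copies}. If $x_s=1$, then $S$ has at least two vertices in $D_s$. Thus
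\[
|S\cap D_s|\ge1-x_{s-1}+x_s\qquad\text{and}\qquad|S\cap U_0|\ge x_0.
\]
Summing, $S$ has at least $r$ vertices in $U_0\cup D_1\cup\dots\cup D_r$. Taking expectations gives
\[
\beta_\cF(Q)\ge\frac r{2+rL+b_1+\dots+b_r}>\frac1{L+\alpha}.
\]

By Lemma~\ref{lem:complete}, it remains to find, for each rational $\alpha'\in[0,\alpha)$, a tiling $\mathcal R$ for which $\beta_\cF(Q(\mathcal R))$ is at most $\beta=1/(L+\alpha')$. Put
\[
b_s=\lceil s\alpha'\rceil-\lceil(s-1)\alpha'\rceil\in\{0,1\},\qquad\xi_s=\beta\big(\lceil s\alpha'\rceil-s\alpha'\big)\in[0,\beta).
\]
For large $r$ the word $b_1\cdots b_r$ lies in $\Lambda$. Let $\mathcal R$ be a tiling with this word. Note that $\xi_0=0$ and
\begin{equation}\label{eq:balance}
\beta|D_s|=\beta(L+b_s)=1-\xi_{s-1}+\xi_s.
\end{equation}
We define a random set $S\subseteq D_1\cup\dots\cup D_r$ one block at a time, so that $\PP(U_s\subseteq S)=\xi_s$. On the event $U_{s-1}\subseteq S$, let $S\cap D_s=\emptyset$. Split the complementary event, which has probability $1-\xi_{s-1}$, into events on which $S\cap D_s$ equals
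\begin{itemize}
\item $U_s$, with probability $\xi_s$;
\item $\{u\}$, with probability $\beta-\xi_s$, for each of the two vertices $u\in U_s$;
\item $\{v\}$, with probability $\beta$, for each $v\in D_s\setminus U_s$.
\end{itemize}
These probabilities sum to $\beta|D_s|-\xi_s$, which is $1-\xi_{s-1}$ by \eqref{eq:balance}. Every vertex lies in $S$ with probability at most $\beta$, and $S$ always meets all the sets \eqref{eq:copies}. By Lemma~\ref{lem:rigid}, it is a transversal.
\end{proof}

\subsection{Proof of the main results}

By Lemmas~\ref{lem:basic} and~\ref{lem:complete}, every graph $Q(\mathcal R)$ satisfies the hypotheses of Proposition~\ref{prop:lower}.

\begin{proof}[Proof of Theorem~\ref{thm:undecidable}]
Given a Turing machine $\mathsf M$, let $\Lambda$ be the set of all nonempty binary words if $\mathsf M$ halts on empty input, and the empty set otherwise. It is recognized by the machine that ignores its input and runs $\mathsf M$. Compute the tiles of Lemma~\ref{lem:tiles} with $\ell=1$, the suitable triple $(\cF_0,k,\Delta)$, and the corresponding $H$, $p$ and $\theta_0$. Recall that $\chi(H)=p+1$.

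If $\mathsf M$ halts, then there is a tiling $\mathcal R$, and $Q(\mathcal R)$ is $\cF_0$-free. Propositions~\ref{prop:lower} and~\ref{prop:upper} give $\dhom(H)=1-1/p$. If $\mathsf M$ does not halt, then there is no tiling. By Lemma~\ref{lem:sound}, every graph with chromatic number greater than $k$ then contains a member of $\cF_0$. So $\beta(\cF_0,k)\ge1/h$, and Proposition~\ref{prop:upper} gives
\[
\dhom(H)\le1-\frac1{p-\min\{1/h,\theta_0\}}<1-\frac1p.
\]
The gap between the two cases is computable from $\mathsf M$. Hence either of the algorithms in the statement would solve the halting problem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reals}]
Let $H$ and $p$ be obtained from the triple $(\cF,k,\Delta)$ of Proposition~\ref{prop:value}. By \eqref{eq:theta}, we have $\beta(\cF,k)=1/(L+\alpha)<\theta_0$. Proposition~\ref{prop:upper} therefore gives
\[
\frac1{1-\dhom(H)}\le p-\frac1{L+\alpha}.
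\]
The reverse inequality follows by applying Proposition~\ref{prop:lower} to the graphs $Q(\mathcal R)$ and using Proposition~\ref{prop:value}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
In Theorem~\ref{thm:reals}, each of $\alpha$ and $\dhom(H)$ is a rational function of the other, with integer coefficients. So they generate the same field over $\mathbb Q$, and one is computable if and only if the other is. For the first statement, take $\alpha=\sum_{i\in I}2^{-i}$, where $I$ is a recursively enumerable set of positive integers that is not decidable. For the second, take $\alpha=2^{-1/d}$.
\end{proof}

\end{document}
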